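\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\Ql{{\mathbb Q_\ell}}
\def\Fq{{\mathbb F_q}}
\def\zn{{\mathbb Z/n}}
\def\kb{{\overline k}}
\def\dv{\operatorname{div}}
\newcommand{\st}[1]{\par\bigskip\noindent\textbf{#1}\ }
\newcommand{\sect}[1]{\par\vspace{12mm}\centerline{\textbf{#1}}\nopagebreak\vspace{7mm}}

\begin{document}

\centerline{\large\textbf{Hasse principles with integral coefficients}}
\centerline{\large\textbf{in positive characteristic}}

\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Over finite fields and global function fields, Kato's complexes are the reductions modulo $n$ of complexes built from Milnor $K$-groups. Jannsen and Kerz--Saito proved the cohomological Hasse principle for these reductions. We prove it in every dimension for the integral complexes, after inverting the characteristic and dividing each term by its maximal divisible subgroup. The main step is a case of the Tate conjecture for higher $K$-theory: for a function field in $m$ variables over a finite field, all Tate classes of degree $m$ and twist $m$ are linear combinations of symbols. We obtain the symbols from a vanishing theorem of Garland type for configurations of hypersurface sections over a large finite field.
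\end{abstract}

\noindent{\small 2020 Mathematics Subject Classification: 14F20, 14G15, 14G25, 19D45\\
Keywords: Hasse principle, Kato complex, Milnor $K$-theory, Tate conjecture}

\sect{\S 0 Introduction}

We study an integral refinement of the Hasse principles conjectured by Kato \cite{Ka}. Let $k$ be a finite field of characteristic $p$, let $G=\mathrm{Gal}(\kb/k)$, and let $K$ be a global function field over $k$. The classical sequence
$$
0\longrightarrow Br(K)\longrightarrow\bigoplus_v Br(K_v)\longrightarrow\Q/\Z\longrightarrow0\leqno(0.1)
$$
is the tensor product with $\Q/\Z$ of an exact sequence of free abelian groups
$$
0\longrightarrow\big((K\otimes_k\kb)^\times\big)_G\longrightarrow\bigoplus_v\Z\longrightarrow\Z\longrightarrow0 .\leqno(0.2)
$$
The second sequence says more than the first: it also shows that divisor classes of degree zero have finite order. Kato's conjectures extend (0.1) to higher dimensions. Our aim is to extend (0.2).

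We first recall the results for finite coefficients. Write $X_a$ for the set of points of dimension $a$ of a variety $X$. Let $K_{(v)}$ be the Henselization of $K$ at $v$, and let a subscript $(v)$ denote base change to it. Kato's complexes $C^{1,0}(X,\zn)$, for $X$ over $k$, and $C^{2,1}(X,\zn)$, for $X$ over $K$ or $K_{(v)}$, have in degree $a$ the terms
$$
\bigoplus_{x\in X_a}H^{a+1}(k(x),\zn(a))\qquad\mbox{and}\qquad\bigoplus_{x\in X_a}H^{a+2}(k(x),\zn(a+1)).
$$
For $n$ prime to $p$ the following holds, by Jannsen \cite{Ja2}, Theorems 0.1, 0.5, 0.6 and (4.12), and by Kerz and Saito \cite{KS}.

\begin{itemize}
\item[(H1)] For a primary function field $F$ in $d$ variables over $K$, the group $H^{d+2}(F,\zn(d+1))$ injects into $\bigoplus_vH^{d+2}(F_{(v)},\zn(d+1))$.
\item[(H2)] For $X$ connected, smooth and projective over $K$, the cokernel of $C^{2,1}(X,\zn)\to\bigoplus_vC^{2,1}(X_{(v)},\zn)$ is a resolution of $\zn$.
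\item[(H3)] For $X$ connected, smooth and projective over $k$, the complex $C^{1,0}(X,\zn)$ is a resolution of $\zn$.
\end{itemize}

\noindent
One may use completions instead of Henselizations, by \cite{Ja2}, 2.12 and 4.11. For the $p$-primary part of (H3), see \cite{Ja2} under resolution of singularities, \cite{JS} in degrees at most $4$, and the announcement \cite{Th}.

The integral groups were introduced by Geisser \cite{Ge}. Put $\Lambda=\Z[1/p]$. If $E$ is one of the fields occurring above and $m$ is its transcendence degree over $k$, let
$$
M(E)=K^M_m(E\otimes_k\kb)_G\otimes\Lambda ,\qquad L(E)=M(E)/J(E),
$$
where $J(E)$ is the maximal divisible subgroup of $M(E)$. The norm residue theorem of Rost and Voevodsky \cite{V} and the Hochschild--Serre spectral sequence give
$$
L(E)/n=M(E)/n\cong H^{m+1}(E,\zn(m))\qquad(p\nmid n).\leqno(0.3)
$$
For a variety $X$ over $k$, $K$ or $K_{(v)}$, the Gersten complex of $X\otimes_k\kb$ induces complexes $M_\bullet(X)$ and
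$$
L_\bullet(X):\quad\cdots\longrightarrow\bigoplus_{x\in X_2}L(k(x))\longrightarrow\bigoplus_{x\in X_1}L(k(x))\longrightarrow\bigoplus_{x\in X_0}L(k(x)).
$$
Up to signs, their reduction modulo $n$ is the Kato complex of $X$. We prove:

\st{Theorem 0.1} For every variety $X$ over $K$, restriction gives an exact sequence of complexes of torsion-free $\Lambda$-modules
$$
0\longrightarrow L_\bullet(X)\longrightarrow\bigoplus_vL_\bullet(X_{(v)})\longrightarrow L'_\bullet(X)\longrightarrow0 .
$$
If $X$ is connected, smooth and projective, then $H_0(L'_\bullet(X))=\Lambda$ and $H_a(L'_\bullet(X))=0$ for $a>0$.

\st{Theorem 0.2} If $X$ is connected, smooth and projective over $k$, then $L_\bullet(X)$ is a complex of torsion-free $\Lambda$-modules with $H_0(L_\bullet(X))=\Lambda$ and $H_a(L_\bullet(X))=0$ for $a>0$.

\bigskip
For $X=\mathrm{Spec}\,K$, Theorem 0.1 is (0.2) with $p$ inverted. Reducing the two theorems modulo $n$ gives back (H1)--(H3). We use these three statements in the proof, but they only show that the higher homology groups are $\Q$-vector spaces. That these spaces vanish is not a formal consequence. For instance, Jannsen extends (H3) to all finitely generated ground fields, whereas the integral analogue fails as soon as there is an elliptic curve of positive rank (Remark 1.3). The additional ingredient is the following theorem.

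\st{Theorem 0.3} Let $E$ be a function field in $m$ variables over $k$, and let $\ell\ne p$ be a prime. Then the Galois symbol
$$
K^M_m(E)\otimes\Ql\longrightarrow\varinjlim_UH^m(U\otimes_k\kb,\Ql(m))^G
$$
is surjective, where $U$ runs through the smooth affine models of $E$.

\bigskip
This is a case of the generalized Tate conjecture over finite fields, see \cite{Ja1}, \S12. It is classical for $m=1$. In higher dimensions, related results have been obtained from special geometric structure. Soul\'e \cite{So} and Kahn \cite{Kah} treat products of curves and similar varieties, and Kondo and Yasuda \cite{KY} construct elements in $K_2$ of elliptic curves over $K$ from Drinfeld modular curves.

Geisser conjectures that Theorem 0.2 holds without inverting $p$ and without dividing by the groups $J(E)$ (\cite{Ge}, Conjecture 5.8). We do not prove this. The prime $p$ can be included if resolution of singularities holds (Remark 1.3). The other missing point is the vanishing of the $J(E)$, which would imply the conjecture of Bass and Tate that $K^M_i(E)$ is torsion for $i>m$. Our results do reduce the rational form of Geisser's conjecture to the top degree:

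\st{Corollary 0.4} Let $a\ge1$. Assume that $H_i(M_\bullet(Y))\otimes\Q=0$ whenever $Y$ is smooth and projective over $k$ of dimension $i$, with $1\le i\le a$. Then $H_a(M_\bullet(X))\otimes\Q=0$ for smooth projective $X$ over $k$ of any dimension. For $a=1$ the assumption is always satisfied.

\bigskip
The proofs have three parts. In \S1 we use weights and alterations, following the method of \cite{Ja2}, to reduce everything to Theorem 0.3. In \S2 we count the hypersurfaces over a large field $\Fq$ which meet given curves in rational points only. In \S3 and \S4 we show that a linear form which kills all symbols kills all Tate classes. Such a linear form gives a cochain whose coboundary has sum zero on each zero-dimensional complete intersection. We choose a representative of minimal norm and add up the squares of these sums. The count from \S2 shows that the diagonal terms dominate, so the representative is zero. The use of a harmonic representative is modelled on Garland's vanishing theorem \cite{Ga}. The off-diagonal terms are bounded by applying the Lang--Weil estimate to the product of a matrix with its transpose, as in Tao's algebraic regularity lemma \cite{Ta}. The argument needs a finite constant field, and we make no claim about number fields.

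\sect{\S 1 First reductions}

We consider fields $E$ of two kinds: finitely generated extensions of $k$, and fields $F_{(v)}$, where $F$ is a primary function field over a global function field. The residue fields of $X_{(v)}$ are of the second kind, relative to finite extensions of $K$ (\cite{Ja2}, (3.12)). Let $m$ be the transcendence degree of $E$ over $k$.

If $E$ is finitely generated, a \emph{chain} of $E$ is a sequence of finitely generated fields $E=E_m,E_{m-1},\ldots,E_0$ of transcendence degrees $m,\ldots,0$, each being the residue field of a given discrete valuation of the preceding one. Let $w$ be the composite valuation. The iterated tame symbol is a map
$$
\rho_w:M(E)\longrightarrow M(E_0)=\Lambda .
$$
A chain $w$ of a function field $F$ over $K$ induces a place $v$ of $K$. Then $F_{(v)}$ embeds into the Henselization of $F$ at $w$, so $\rho_w$ is defined on $M(F_{(v)})$ as well. By the chains of $F_{(v)}$ we mean the chains of $F$ above $v$. In both cases we write $\rho=(\rho_w)_w$.

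Fix a prime $\ell\ne p$ and put
$$
W(E)=\varinjlim_UH^m(U\otimes_k\kb,\Ql(m))_G ,
$$
where $U$ runs through the regular affine models of $E$ over $k$, respectively over $K_{(v)}$. The Galois symbol and the iterated residues in Galois cohomology give maps
$$
M(E)\longrightarrow W(E)\longrightarrow\big(\varprojlim_rH^{m+1}(E,\Z/\ell^r(m))\big)\otimes\Q\longrightarrow\prod_w\Ql ,\leqno(1.1)
$$
whose composition is $\rho$, with a suitable choice of signs.

\st{Lemma 1.1} (a) The map $W(E)\to\prod_w\Ql$ is injective, and the coinvariants in the definition of $W(E)$ may be replaced by invariants.

\noindent(b) One has $J(E)=\ker\rho$. The group $L(E)$ is torsion-free, and the Galois symbol induces an injection $L(E)\otimes\Ql\to W(E)$.

\st{Proof} (a) Let $H$ be the generalized eigenspace of Frobenius for the eigenvalue $1$ in $H^m(U\otimes\kb,\Ql(m))$. By de Jong's theorem \cite{dJ} there is an alteration $U'\to U$ with $U'=Z\smallsetminus D$, where $Z$ is regular and projective over $k$, respectively over the valuation ring of $K_{(v)}$, and $D$ is a divisor with simple normal crossings. Pull-back to $U'$ is injective because there is a trace map. Let $D^{[j]}$ be the disjoint union of the $j$-fold intersections of components of $D$. In the spectral sequence
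$$
E_2^{i,j}=H^i(D^{[j]}\otimes\kb,\Ql(m-j))\Longrightarrow H^{i+j}(U'\otimes\kb,\Ql(m))
$$
the term $E_2^{i,j}$ has weights at most $i+2j-2m$, by \cite{De} and, in the second case, proper base change. For $i+j=m$ this bound is negative unless $j=m$. Hence $H$ injects into $H^0(D^{[m]}\otimes\kb,\Ql)$, where Frobenius has finite order. So Frobenius is trivial on $H$, and $H$ agrees with both the invariants and the coinvariants. The components of the injection are iterated residues along chains of the function fields of $U'$. These are multiples of the residues along the induced chains of $E$, which proves (a).

(b) Clearly $J(E)\subset\ker\rho$. Let $x\in\ker\rho$. By (a), $x$ vanishes in $W(E)$, so $x\otimes\ell^{-1}$ vanishes in $H^{m+1}(E,\Ql/\Z_\ell(m))$. The group $H^{m+1}(E,\Z/\ell(m))$ injects into the latter, because $H^m(E,\Ql/\Z_\ell(m))$ is divisible by the norm residue theorem. By (0.3) we get $x=\ell x'$, and then $x'\in\ker\rho$. As $\ell\neq p$ was arbitrary, $\ker\rho$ is divisible. Thus $L(E)$ embeds into $\prod_w\Lambda$. The last claim follows because $(\prod_w\Lambda)\otimes\Ql\to\prod_w\Ql$ is injective. \hfill$\square$

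\bigskip
In particular the second map in (1.1) is injective. Therefore the maps $M(E)\to W(E)$ commute with norms and residues, since this is so for finite coefficients.

Next we need the rational form of \cite{Ja2}, Theorem 0.7. Let $K_0$ be $k$ or $K$, and let $G_0$ be its absolute Galois group. For a variety $Z$ over $K_0$, let $H_i(\overline Z)$ be the dual of $H^i_c(Z\otimes\overline{K_0},\Ql)$. For $x\in X_a$ put
$$
W_{K_0}(x)=\varinjlim_UH_a(\overline U)_{G_0}=\varinjlim_UH^a(U\otimes\overline{K_0},\Ql(a))_{G_0},
$$
where $U$ runs through the dense open subsets of the closure of $x$. Thus $W_k(x)=W(k(x))$.

\st{Lemma 1.2} If $X$ is connected, smooth and projective over $K_0$, the Gersten complex with terms $\bigoplus_{x\in X_a}W_{K_0}(x)$ is a resolution of $\Ql$.

\st{Proof} We may pass to the perfect hull of $K_0$. By \cite{dJ} and cohomological descent, $H_i(\overline Z)$ has a weight filtration whose graded piece of weight $-j$ is a subquotient of the group $H_j$ of a smooth projective variety. So the weights are at most $0$, and $G_0$ acts on the piece of weight $0$ through a finite group. Taking coinvariants is exact on such representations. Hence the groups $H_i(\overline Z)_{G_0}$ have long exact localization sequences and a niveau spectral sequence.

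For $U$ smooth and affine of dimension $a$ we have $H_i(\overline U)=H^{2a-i}(\overline U,\Ql(a))$. This vanishes for $i<a$ and has negative weights for $i>a$. The spectral sequence therefore reduces to the complex of the lemma, whose homology is $H_i(\overline X)_{G_0}$. Finally, $H_i(\overline X)$ is pure of weight $-i$. \hfill$\square$

\bigskip
For the rest of this section we assume Theorem 0.3. Together with Lemma 1.1 it gives
$$
L(E)\otimes\Ql\stackrel{\sim}{\longrightarrow}W(E)\leqno(1.2)
$$
for finitely generated $E$. We shall use the following observation. A complex $A$ of torsion-free $\Lambda$-modules is exact if $A\otimes\Ql$ is exact and $A/n$ is exact for all $n$ prime to $p$. Indeed, the second condition makes the homology uniquely divisible, and the first makes it torsion.

\st{Proof of Theorem 0.2} The terms of $L_\bullet(X)$ are torsion-free by Lemma 1.1. The degree of zero-cycles on $X\otimes\kb$ gives a surjective augmentation to $\Lambda$. The augmented complex is exact modulo $n$ by (H3). It is exact after tensoring with $\Ql$ by (1.2) and Lemma 1.2. \hfill$\square$

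\st{Proof of Theorem 0.1} Let $F$ be a primary function field in $d=m-1$ variables over $K$. Choose a morphism $\pi:U\to S$ of smooth affine $k$-varieties with function fields $F$ and $K$. After shrinking $S$, the sheaves $R^i\pi_*\Ql$ are lisse and commute with base change, and they vanish for $i>d$. Put $\mathcal V=R^d\pi_*\Ql(d)$ and $\overline S=S\otimes\kb$. Then $H^m(U\otimes\kb,\Ql(m))=H^1(\overline S,\mathcal V(1))$, and similarly over $K_{(v)}$. There is an exact sequence
$$
H^1(\overline S,\mathcal V(1))\longrightarrow\bigoplus_{v\notin S}H^1(K_{(v)}\otimes\kb,\mathcal V(1))\longrightarrow H^2_c(\overline S,\mathcal V(1))\longrightarrow0 ,
$$
and the first group restricts to zero at the places of $S$. Taking $G$-coinvariants and passing to the limit, we get an exact sequence
$$
W(F)\longrightarrow\bigoplus_vW(F_{(v)})\longrightarrow W_K(\mathrm{Spec}\,F)\longrightarrow0 .\leqno(1.3)
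$$
On the summand for $v$, the second map is the projection from the coinvariants of $\mathcal V$ under a decomposition group to the coinvariants under the full Galois group. So it is surjective on each summand. It follows that each map $W(F)\to W(F_{(v)})$ is surjective, and hence that (1.2) also holds for $E=F_{(v)}$.

Since $L(F_{(v)})\subset W(F_{(v)})$, the restriction map sends $L(F)$ into the direct sum of the $L(F_{(v)})$. It is injective, because every chain of $F$ lies above some place. Its cokernel is torsion-free, because the map stays injective modulo $n$ by (H1). Apply this to each residue field of $X$, regarded as a function field over the separable closure of $K$ in it. This gives the first assertion.

Now let $X$ be connected, smooth and projective. Push-forward to $\bigoplus_vL(K_{(v)})=\bigoplus_v\Lambda$, followed by the sum, gives an augmentation of $L'_\bullet(X)$. It maps the summand of each closed point of $X_{(v)}$ onto $\Lambda$. The augmented complex is exact modulo $n$ by (H2). By (1.2) and (1.3), $L'_\bullet(X)\otimes\Ql$ is the complex of Lemma 1.2 for $K_0=K$. Here the differentials agree up to sign, since the edge maps used for (1.3) commute with residues and corestrictions (compare \cite{Ja2}, 3.15 and 4.14). So the augmented complex is exact. \hfill$\square$

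\st{Proof of Corollary 0.4} We show by induction on $i\le a$ that $J(E)\otimes\Q=0$ for function fields $E$ in $i$ variables over $k$. This is clear for $i=0$. For $i>0$ we may replace $E$ by a finite extension, so we may assume that $E$ has a smooth projective model $Y$. The differentials preserve divisible subgroups. By induction, $J(E)\otimes\Q$ is therefore contained in $H_i(M_\bullet(Y))\otimes\Q=0$.

Thus the surjection $M_\bullet(X)\otimes\Q\to L_\bullet(X)\otimes\Q$ is bijective in degrees at most $a$, and Theorem 0.2 applies. For a curve $Y$, the assumption says that the units on $Y$ have finite order. \hfill$\square$

\st{Remark 1.3} (a) Assume resolution of singularities over $k$, in the sense of \cite{Ja2}, 4.18. Then Theorem 0.2 holds with $\Z$ in place of $\Lambda$ in all definitions. Indeed, (0.3) holds for $n=p$ by the theorem of Bloch, Gabber and Kato, and (H3) then holds for $n=p$ by \cite{Ja2}, Theorem 0.6. Induction on $m$, using smooth projective models, shows that a class in $M(E)/p$ with trivial residues along all chains is zero. So $\ker\rho$ is also $p$-divisible, and the proof above applies.

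\noindent(b) Let $X$ be an elliptic curve over a finitely generated field $K_0$. Consider the Galois coinvariants of the complex $\overline{K_0}(X)^\times\to\mathrm{Div}(\overline X)$. After tensoring with $\Q$, the homology in degree $0$ is $\Q\oplus(X(K_0)\otimes\Q)$, whether or not the divisible subgroups have been factored out. So \cite{Ja2}, Theorem 0.7 has no such integral form over general finitely generated fields.

\sect{\S 2 Hypersurface sections which split completely}

Fix a projective space $\mathbb P$ and an integer $N\ge5$. Let $V$ be the space of forms of degree $N$ on $\mathbb P$ over $\kb$, and let $g=\dim V$. Every finite subscheme of length at most $N+1$ imposes independent conditions on $V$. In this section $B$ is a set of at most two points of $\mathbb P$, and $V_B\subset V$ is the subspace of forms vanishing on $B$. Divisors with simple normal crossings are always reduced.

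\st{Lemma 2.1} Let $X\subset\mathbb P$ be smooth and connected of dimension $m\geq 1$, and let $D$ be a divisor with simple normal crossings on $X$. Assume that no point of $B$ lies on $m$ components of $D$. Then for general $h\in V_B$ the divisor $\dv h$ on $X$ is smooth, and $D+\dv h$ has simple normal crossings. If the data are defined over $\Fq$, there are $O(q^{g-|B|-1})$ exceptions in $V_B(\Fq)$, with a constant depending only on $X\subset\mathbb P$, $N$ and $\deg D$.

\st{Proof} Let $Z$ be $X$ or an irreducible component of an intersection of components of $D$. We have to exclude the forms whose restriction to $Z$ lies in $\mathfrak m_z^2$ for some $z\in Z$. For $z\notin B$ these are $\dim Z+1$ independent conditions on $V_B$. To see this, multiply the linear forms by a form of degree $N-1$ which vanishes on $B$ but not at $z$. For $z\in B$ we get in the same way $\dim Z\ge1$ conditions. So the exceptions lie in a proper closed subset. Its degree is bounded, because the data vary in a family of finite type. \hfill$\square$

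\st{Lemma 2.2} Let $\Gamma_1,\ldots,\Gamma_r\subset\mathbb P$ be distinct smooth, geometrically connected, projective curves over $\Fq$, and let the points of $B$ be rational. Put $d_\nu=N\deg\Gamma_\nu-|B\cap\Gamma_\nu|$. The number of $h\in V_B(\Fq)$ whose zeros on each $\Gamma_\nu$ are simple and rational is
$$
q^{g-|B|}\Big(\prod_\nu\frac1{d_\nu!}+O(q^{-1/2})\Big).
$$
The constant depends only on $\mathbb P$, $N$ and $\sum\deg\Gamma_\nu$.

\st{Proof} We use the monodromy argument behind the uniform position principle (\cite{Ha}, and \cite{BH} in positive characteristic). Let $V'\subset V_B$ be the open set of forms which vanish identically on no $\Gamma_\nu$. Regard $h$ as a section of $\mathcal O(N)(-B\cap\Gamma_\nu)$ on $\Gamma_\nu$. Its zeros define a finite flat cover $I_\nu\to V'$ of degree $d_\nu$. This linear system has no base points and separates points. So $I_\nu$ is open in a vector bundle over $\Gamma_\nu$, and in particular it is smooth. Likewise, the variety of forms with an ordered pair of distinct zeros is irreducible. A general form has only simple zeros, by the count in Lemma 2.1. Thus $I_\nu\to V'$ is generically \'etale, with doubly transitive geometric monodromy.

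Choose $z\in\Gamma_\nu(\kb)$ outside $B$ and the other curves, and consider the forms in $V_B$ with a multiple zero at $z$ on $\Gamma_\nu$. A multiple zero at another given point outside $B$, on one of the curves, imposes two further conditions, because $N+1\ge6$. A triple zero at $z$, or a multiple zero at a point of $B$, imposes one. So a general such form $h$ has a double zero at $z$ and otherwise only simple zeros. Over the strict Henselization of $V'$ at $h$, the cover $\coprod_\mu I_\mu$ is then a union of sections and one regular local piece of degree two. Hence the geometric monodromy group of this cover contains a transposition of two sheets of $I_\nu$. By double transitivity, the group is the full product of the symmetric groups $S_{d_\nu}$.

Consequently the forms with simple zeros, together with an ordering of their zeros outside $B$ on each curve, make up a geometrically irreducible variety of dimension $g-|B|$. It is defined by a bounded number of equations and inequations of bounded degree. Now apply the Lang--Weil estimate \cite{LW} and divide by the number of orderings. \hfill$\square$

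\sect{\S 3 A vanishing theorem of Garland type}

Let $X\subset\mathbb P$ be smooth, connected and projective of dimension $m\ge1$ over $\kb$. Fix finitely many forms $f_1,\ldots,f_r\in V$ such that $\sum\dv f_i$ has simple normal crossings on $X$, and call them \emph{special}. Any other form whose divisor on $X$ is smooth is called \emph{ordinary}. A tuple $s=(s_1,\ldots,s_i)$ of special or ordinary forms is \emph{transversal} if the sum of their divisors has simple normal crossings. A \emph{corner} of length $i$ is a pair $(s;y)$, where $s$ is transversal and $y\in X(\kb)$ lies on exactly one component of each of the $i$ divisors.

Let $R$ be a field of characteristic zero. Let $A^i$ be the space of $R$-valued functions on the corners of length $i$ which are alternating in $s$. Define $\delta:A^{i-1}\to A^i$ by
$$
\delta\varphi(s_1,\ldots,s_i;y)=\sum_{a=1}^i(-1)^{a-1}\varphi(s_1,\ldots,\widehat{s_a},\ldots,s_i;y).
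$$
A transversal $m$-tuple $s$ has $e=N^m\deg X$ common zeros, and each of them gives a corner. For $\psi\in A^m$ let $\Sigma\psi(s)=\sum_y\psi(s;y)$ be the sum over these zeros. A transversal $(m-1)$-tuple $s$ cuts out a curve. We call $b\in A^{m-1}$ \emph{flat} if $b(s;y)$ depends only on $s$ and on the irreducible component of this curve through $y$. The aim of this section is the following result.

\st{Theorem 3.1} Let $\varphi\in A^{m-1}$, and put $\psi=\delta\varphi$. Assume that
$$
\sum_{a=0}^m(-1)^a\,\Sigma\psi(s_0,\ldots,\widehat{s_a},\ldots,s_m)=0\leqno(3.1)
$$
for all transversal tuples $(s_0,\ldots,s_m)$. Then $\psi=\delta b$ for a flat function $b$.

\bigskip
We first prove a version over $\Fq$ in which the special forms are held fixed. Let $f$ be a tuple of $t<m$ distinct special forms, and put $j=m-t$. The irreducible components $Y_\nu$ of the zero set of $f$ in $X$ are smooth of dimension $j$. Put $e_\nu=N^j\deg Y_\nu$. Let $\Fq$ be a field over which $X$, the special forms and the $Y_\nu$ are defined. Implied constants will be independent of $q$.

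Call a tuple $l$ of ordinary forms in $V(\Fq)$ \emph{good} if $(f,l)$ is transversal. A good $(j-1)$-tuple $l$ cuts out a smooth curve $\Gamma_\nu(l)$ on each $Y_\nu$. These curves are distinct, they are geometrically connected as complete intersections in $Y_\nu$, and $N\deg\Gamma_\nu(l)=e_\nu$. A good $j$-tuple $l$ is \emph{split} if all common zeros of $(f,l)$ are rational over $\Fq$.

Let $A_q^i$ be the space of functions $\varphi(l;y)$, alternating in $l$, on the corners $(f,l;y)$ with $l$ a good $i$-tuple and $y\in X(\Fq)$. Put $A_q^{-1}=0$. On these spaces $\delta$ omits only entries of $l$. The point $y$ of such a corner lies on exactly one component $Y_{\nu(y)}$. Let $A_q^\circ\subset A_q^{j-1}$ consist of the alternating functions of the form $b(l,\nu(y))$ with $\sum_\nu e_\nu b(l,\nu)=0$ for all $l$.

\st{Proposition 3.2} Let $q$ be sufficiently large. If $\varphi\in A_q^{j-1}$ satisfies $\sum_y\delta\varphi(l;y)=0$ for all split $l$, then $\varphi\in A_q^\circ+\delta A_q^{j-2}$.

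\st{Proof} The claim concerns matrices with rational entries, so we may take $R=\mathbb R$. We give $A_q^{j-1}$ the norm $\|\varphi\|^2=\sum\varphi(l;y)^2$. All elements of $A_q^\circ+\delta A_q^{j-2}$ satisfy the hypothesis. We may therefore assume that $\varphi$ is orthogonal to this subspace, and we must show that $\varphi=0$. Orthogonality has two consequences.

\begin{itemize}
\item[(i)] For a good $(j-1)$-tuple $l$, the sums $\sigma_\nu(l)=\sum_{\nu(y)=\nu}\varphi(l;y)$ are proportional to the $e_\nu$. In particular $\sigma_\nu(l)\sigma_\mu(l)\ge0$.
\item[(ii)] If $j\ge2$, then $\sum_h\varphi(l,h;y)=0$ for each good $(j-2)$-tuple $l$ and each $y$.
\end{itemize}

\noindent
Here and below, sums run over all arguments for which the terms are defined. Square the hypothesis and sum over all split tuples. Since $\varphi$ is alternating and the set of split tuples is stable under permutations, we get
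$$
0=j\,(T_1+T_2)-j(j-1)\,(T_3+T_4),\leqno(3.2)
$$
where
\begin{align*}
T_1+T_2&=\sum_{(l,h)\ \rm split}\ \sum_{y,y'}\varphi(l;y)\,\varphi(l;y'),\\
T_3+T_4&=\sum_{(l,h,h')\ \rm split}\ \sum_{y,y'}\varphi(l,h;y)\,\varphi(l,h';y').
\end{align*}
The points $y,y'$ run through the common zeros of $f$ and the split tuple. The terms with $y=y'$ make up $T_1$ and $T_3$, and the others make up $T_2$ and $T_4$. The second line is absent for $j=1$. For $B=\{y\}$ or $B=\{y,y'\}$ put
$$
n_B=q^{g-|B|},\qquad c_B=\prod_\nu\frac1{(e_\nu-|B\cap Y_\nu|)!}\,.
$$

\medskip\noindent\emph{The terms $T_1$ and $T_2$.}
Let $l$ be a good $(j-1)$-tuple such that $(f,l)$ forms a corner with each point of $B$. By Lemmas 2.1 and 2.2,
$$
\#\{h\in V_B(\Fq):(l,h)\mbox{ is split}\}=n_B\,(c_B+O(q^{-1/2})).\leqno(3.3)
$$
Taking $B=\{y\}$, we find a constant $c>0$ such that, for large $q$,
$$
T_1\ge c\,q^{g-1}\|\varphi\|^2 .\leqno(3.4)
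$$
For $B=\{y,y'\}$ the positive number $c_B=c_{\nu\mu}$ depends only on $\nu=\nu(y)$ and $\mu=\nu(y')$. So the main term of (3.3) contributes
$$
q^{g-2}\sum_l\sum_{\nu,\mu}c_{\nu\mu}\,\sigma_\nu(l)\sigma_\mu(l)+O(q^{g-2}\|\varphi\|^2)
$$
to $T_2$, where the error accounts for the missing diagonal. The sum is non-negative by (i). Each curve has $O(q)$ rational points, so $(\sum_y|\varphi(l;y)|)^2=O(q)\sum_y\varphi(l;y)^2$. This bounds the contribution of the error in (3.3), and we obtain
$$
T_2\ge-O(q^{g-3/2})\,\|\varphi\|^2 .\leqno(3.5)
$$

\medskip\noindent\emph{A matrix estimate.}
Now let $j\ge2$. Fix a good $(j-2)$-tuple $l$ such that $(f,l)$ forms a corner with each point of $B$. Let $H_B$ be the set of $h\in V_B(\Fq)$ for which $(l,h)$ is good. It has $n_B(1+O(q^{-1}))$ elements. For $h,h'\in H_B$ put $w(h,h')=1$ if $(l,h,h')$ is split, and $w(h,h')=0$ otherwise. We claim that the matrix $P=(w(h,h')-c_B)$ has operator norm
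$$
\|P\|=O(n_B\,q^{-1/4}).\leqno(3.6)
$$
The row sums of $w$ are given by (3.3). Suppose that $h''\in H_B$ vanishes identically on none of the curves $\Gamma_\nu(l,h)$. Then Lemma 2.2 applies to the curves $\Gamma_\nu(l,h)$ and $\Gamma_\nu(l,h'')$ taken together. With Lemma 2.1 it gives
$$
\sum_{h'}w(h,h')\,w(h'',h')=n_B\,(c_B^2+O(q^{-1/2})).
$$
Hence the entry of $PP^t$ at $(h,h'')$ is $O(n_Bq^{-1/2})$. For fixed $h$, the remaining forms $h''$ lie in a bounded number of proper subspaces of $V_B$. There are $O(n_B/q)$ of them, and the corresponding entries are $O(n_B)$. So the absolute values in each row of the symmetric matrix $PP^t$ add up to $O(n_B^2q^{-1/2})$. This proves (3.6).

\medskip\noindent\emph{The terms $T_3$ and $T_4$.}
Let $u_{l,y}$ be the function $h\mapsto\varphi(l,h;y)$, extended by zero to $V_{\{y\}}(\Fq)$. Then $\sum_{l,y}\|u_{l,y}\|^2=\|\varphi\|^2$, and each $u_{l,y}$ has sum zero by (ii). Hence (3.6) gives
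$$
T_3=\sum_{l,y}\langle u_{l,y},Pu_{l,y}\rangle=O(q^{g-5/4})\,\|\varphi\|^2 .\leqno(3.7)
$$
For $B=\{y,y'\}$ let $u_{l,y,y'}$ be the restriction of $u_{l,y}$ to $H_B$, and let $\tau(l,y,y')$ be the sum of its values. Then
$$
T_4=\sum_l\sum_{y\ne y'}\Big(\langle u_{l,y,y'},Pu_{l,y',y}\rangle+c_B\,\tau(l,y,y')\,\tau(l,y',y)\Big).
$$
For given $(l,h)$ there are only $O(q)$ points $y'$, so $\sum_{y'}\|u_{l,y,y'}\|^2=O(q)\|u_{l,y}\|^2$. By (3.6), the first terms add up to $O(q^{g-5/4})\|\varphi\|^2$.

For the second terms, let $\chi_{y'}$ be the function on $V_{\{y\}}(\Fq)$ obtained by subtracting $1/q$ from the characteristic function of the hyperplane $h(y')=0$. By (ii), $\tau(l,y,y')=\langle u_{l,y},\chi_{y'}\rangle$. Three distinct points impose independent conditions on $V$, so the $\chi_{y'}$ are pairwise orthogonal. Moreover $\|\chi_{y'}\|^2\le q^{g-2}$. Bessel's inequality gives $\sum_{y'}\tau(l,y,y')^2\le q^{g-2}\|u_{l,y}\|^2$. Altogether,
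$$
T_4=O(q^{g-5/4})\,\|\varphi\|^2 .\leqno(3.8)
$$

Substituting (3.4), (3.5), (3.7) and (3.8) into (3.2), we get
$$
0\ge\big(jc-O(q^{-1/4})\big)\,q^{g-1}\|\varphi\|^2 .
$$
For large $q$ this forces $\varphi=0$. \hfill$\square$

\st{Proof of Theorem 3.1} Flat functions satisfy the hypothesis (3.1). Indeed, if $b$ is flat, then $\Sigma\delta b$ is the coboundary of the function $s\mapsto\sum_\Gamma N\deg\Gamma\cdot b(s;\Gamma)$ on transversal $(m-1)$-tuples, where $\Gamma$ runs through the components of the curve cut out by $s$. So we are free to change $\varphi$ by flat functions.

Let $0\le t\le m$, and assume that $\psi$ vanishes on all corners with fewer than $t$ special entries. We show that, after such a change, it also vanishes on those with $t$ special entries. By induction this proves the theorem.

Fix a tuple $f$ of $t$ distinct special forms. Let $(f,l;y)$ be a corner of length $m$, where $l=(l_1,\ldots,l_j)$ consists of ordinary forms, and write $l^{(a)}$ for $l$ with $l_a$ omitted. Let $h$ be general in $V$, and let $h_y$ be general in $V_{\{y\}}$. By Lemma 2.1, the tuple $(f,h,l)$ is transversal, and any $m$ entries of $(f,h_y,l)$ form a corner with $y$. Apply (3.1) to the first tuple and the formal identity $\delta\delta\varphi=0$ to the second. The terms which omit an entry of $f$ vanish by assumption, so we get
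$$
\Sigma\psi(f,l)=\sum_{a=1}^j(-1)^{a-1}\,\Sigma\psi(f,h,l^{(a)}),\leqno(3.9)
$$
$$
\psi(f,l;y)=\sum_{a=1}^j(-1)^{a-1}\,\psi(f,h_y,l^{(a)};y).\leqno(3.10)
$$
For $t=m$, formula (3.10) says that $\psi(f;y)=0$, and we are done.

Let $t<m$. We look for a flat function $b$, supported on the corners whose special entries are exactly those of $f$, such that
$$
\delta b(f,l;y)=\psi(f,l;y)\quad\mbox{for all }(l;y)\mbox{ as above}.\leqno(3.11)
$$
For such a $b$, the function $\delta b$ vanishes on the corners with any other set of at most $t$ special entries. Subtracting one such $b$ for each set of $t$ special forms will therefore complete the induction step.

Each linear equation in (3.11) involves only finitely many unknowns. So the system is solvable if all its finite subsystems are. It thus suffices to solve the equations for which $l$ and $y$ are rational over a large field $\Fq$. There are finitely many of these. We can therefore choose $h$ and the $h_y$ over $\kb$ so that they are general for all rational corners at once. Define $\varphi'\in A_q^{j-1}$ by
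$$
\varphi'(l';y)=\psi(f,h_y,l';y)-b_0(l'),\qquad b_0(l')=\tfrac1e\,\Sigma\psi(f,h,l').
$$
By (3.9) and (3.10),
$$
\delta\varphi'(l;y)=\psi(f,l;y)-\tfrac1e\,\Sigma\psi(f,l).
$$
If $l$ is split, the sum of this expression over the $e$ common zeros vanishes. Proposition 3.2 gives $b_1\in A_q^\circ$ with $\delta\varphi'=\delta b_1$. Hence $\psi(f,l;y)=\delta(b_0+b_1)(l;y)$ for all rational $(l;y)$. So $b(f,l';y)=(-1)^t(b_0+b_1)(l';y)$ solves our finite subsystem. \hfill$\square$

\sect{\S 4 Proof of Theorem 0.3}

For a smooth variety $U$ of dimension $m$ over $\kb$, a \emph{Tate class} is an element of $H^m(U,\Ql(m))$ which is fixed by a power of Frobenius. Let $X$ be smooth, connected and projective of dimension $m$ over $\kb$. In the direct limit of these groups over the dense open $U\subset X$, let $T(X)$ be the span of the Tate classes on complements of divisors with simple normal crossings. A \emph{flag} is a sequence $\xi=(X\supset Z_1\supset\dots\supset Z_m)$ of smooth irreducible closed subvarieties, with $Z_i$ of codimension $i$. Let $\partial_\xi$ be the iterated residue along $\xi$.

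\st{Lemma 4.1} The maps $\partial_\xi$ define an injection $T(X)\to\bigoplus_\xi\Ql$.

\st{Proof} We use induction on $m$, the case $m=0$ being trivial. An element of $T(X)$ has non-zero residues along only finitely many prime divisors $Z$. These divisors are smooth, and the residues lie in $T(Z)$. If all $\partial_\xi$ vanish on the element, then all these residues vanish, by induction. Now apply Lemma 1.2 in degree $m$ over a sufficiently large finite field, using Lemma 1.1(a) to identify invariants with coinvariants. \hfill$\square$

\st{Proposition 4.2} Let $m\ge1$, and let $D=\sum D_i$ be a divisor with simple normal crossings on $X$. At the generic point of $X$, every Tate class $\gamma$ on $X\smallsetminus D$ is a $\Ql$-linear combination of symbols.

\st{Proof} Embed $X$ in $\mathbb P$. Choose $N\ge5$ so large that $V$ maps onto $H^0(X,\mathcal O(N))$ and all the sheaves $\mathcal O(N)(-D_i)$ are very ample. By Bertini's theorem there are forms $f_i\in V$ with $\dv f_i=D_i+D_i'$ such that $\sum\dv f_i$ has simple normal crossings. We take them as the special forms of \S3, and we let $R=\Ql$.

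For each transversal tuple $(s_0,\ldots,s_m)$, the symbol
$$
\{s_1/s_0,\ldots,s_m/s_0\}\leqno(4.1)
$$
defines an element of $T(X)$. Let $\lambda$ be a linear form on $T(X)$ which vanishes on all these elements. It suffices to prove that $\lambda(\gamma)=0$.

By Lemma 4.1 we can write $\lambda=\sum_\xi\mu(\xi)\partial_\xi$ for some function $\mu$ on the set of flags. A corner $(s;y)$ of length $m-1$ determines a flag $\xi(s;y)$: for $i<m$ its member $Z_i$ is the component of $\{s_1=\dots=s_i=0\}$ through $y$, and $Z_m=\{y\}$. Define $\varphi\in A^{m-1}$ by
$$
\varphi(s;y)=(-1)^{m-1}\sum_{\pi\in S_{m-1}}\mathrm{sgn}(\pi)\,\mu\big(\xi(s_{\pi(1)},\ldots,s_{\pi(m-1)};y)\big).
$$

Let $\beta$ be a Tate class on the complement of a divisor with simple normal crossings. The only flags contributing to $\lambda(\beta)$ come from a point $y$ lying on $m$ components, together with an ordering of these components. The iterated residue is alternating in the ordering. Suppose that the components through $y$ are those given by a corner $(s;y)$ of length $m$, and let $\partial_{s,y}\beta$ be the residue for the ordering of $s$. Then the $m!$ flags ending in $y$ contribute
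$$
\partial_{s,y}\beta\cdot\delta\varphi(s;y).\leqno(4.2)
$$

First let $\beta$ be the symbol (4.1). Up to a sign depending only on $m$, its residue at $y$ is the determinant of the orders of the functions $s_i/s_0$ along the components through $y$. This determinant is zero if two of the components belong to the same form. At a common zero of $s_0,\ldots,\widehat{s_a},\ldots,s_m$ it is $(-1)^a$. By (4.2), the vanishing of $\lambda$ on the symbols (4.1) is therefore exactly condition (3.1). Theorem 3.1 gives a flat function $b$ with $\delta\varphi=\delta b$.

Now let $\beta=\gamma$. A point $y$ lying on $m$ components of $D$ forms a corner with the corresponding forms $f_i$. We replace $\delta\varphi$ by $\delta b$ in (4.2) and collect the terms belonging to each curve. This gives
$$
\lambda(\gamma)=(-1)^{m-1}\sum_{I,\,\Gamma}b(f_I;\Gamma)\sum_{y\in\Gamma}\partial_y(\gamma_{I,\Gamma}).
$$
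Here $I$ runs through the increasing $(m-1)$-tuples of indices, $\Gamma$ runs through the components of $\bigcap_{i\in I}D_i$, and $\gamma_{I,\Gamma}$ is the iterated residue of $\gamma$ along the $D_i$ with $i\in I$. It is a class in $H^1(\,\cdot\,,\Ql(1))$ of an open part of the smooth projective curve $\Gamma$, and $\partial_y$ is its residue at $y$. Each inner sum is zero by the residue theorem. Hence $\lambda(\gamma)=0$. \hfill$\square$

\st{Proof of Theorem 0.3} We may assume that $m\ge1$. Let $\gamma$ be a $G$-invariant class on $U\otimes\kb$. By \cite{dJ} there is an alteration of $U$ which is the complement of a divisor with simple normal crossings in a smooth projective variety over a finite extension of $k$. By Proposition 4.2, the restriction of $\gamma$ to some finite extension $E'$ of $E$ comes from an element $x\in K^M_m(E')\otimes\Ql$. The Galois symbol commutes with norms, as noted after Lemma 1.1. So $\gamma$ is the image of $[E':E]^{-1}N_{E'/E}(x)$. \hfill$\square$

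\bigskip
By \S1, this also completes the proofs of Theorems 0.1 and 0.2 and of Corollary 0.4.

\end{document}
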